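# The Prandtl expansion without normal analyticity, for incompatible data in two- and three-dimensional domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the no-slip Navier–Stokes equations in a half-space, or in a bounded or exterior domain with analytic boundary, in dimension two or three. The initial velocity lies in $H^s$, $s\ge4$, and may slip along the wall. It is analytic only in the tangential directions, and only in an arbitrarily thin collar of the wall. We prove existence on a time interval independent of the viscosity $\nu$, and we justify the boundary layer expansion in powers of $\sqrt{\nu t}$ through order $s-3$, uniformly down to $t=0$.

## 1. Introduction

We study the limit $\nu\to0$ in
$$
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=0,\quad \operatorname{div}u=0,\quad u|_{\partial\Omega}=0\ \ (t>0),\quad u|_{t=0}=u^{\rm in}. \tag{NS}
$$
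The datum is *incompatible* if its tangential trace is nonzero.

### 1.1 Previous results

Sammartino and Caflisch [SC] justified the Prandtl expansion in a half-space for compatible analytic data. Argenziano, Cannone and Sammartino [ACS] extended this to incompatible data. Their data lie in $H^l$, $l\ge6$, and are analytic in all variables throughout the half-space. Their remainder, after first-order correctors, is $O(\sqrt\nu)$.

The other principal results are the following.

* **Flat walls.** The expansion holds if the initial vorticity vanishes near the wall [Ma, FTZ]. Building on [NN1], the papers [KVW, Wa] prove the inviscid limit for data analytic only near the wall. For compatible data of this kind in two dimensions, [KNVW] proves the leading-order expansion with error $O(\sqrt\nu)$. Vortex patches and point vortices away from the wall of a half-plane are treated in [HWYZ, WYZ].
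* **Curved walls in two dimensions.** The expansion for analytic data is in [WW]. The inviscid limit for compatible $H^5$ data analytic near the wall of a bounded domain is in [BNNT]. The exterior of a disc is treated in [NN2].

All these results use analyticity near the wall in the normal variable as well as the tangential ones. Normal analyticity has been avoided under structural assumptions, such as symmetry or concavity of the layer [GMM]. Bardos, Nguyen, Nguyen and Titi note that it can be dropped for the Prandtl equation, and add [BNNT, §1.3]:

> "It is not known however if such an assumption can be dropped at the level of Navier-Stokes equations."

There is an obstruction already for the Euler equations: analyticity in one Eulerian direction can be lost instantly [CKV]. For the persistence of the stronger conormal analyticity, see [IKS].

### 1.2 The theorem

Let $d\in\{2,3\}$. Let $\Omega$ be $\mathbb R^d_+$, or a bounded or exterior domain with compact real-analytic boundary. Write $\Gamma=\partial\Omega$. Near $\Gamma$, let $y(x)$ be the signed distance to $\Gamma$, positive in $\Omega$, and let $\gamma(x)$ be the nearest point of $\Gamma$. Put
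$$
n=\nabla y,\qquad P=I-n\otimes n,\qquad \Omega_h=\{x\in\Omega:y(x)<h\}.
$$
For small $\zeta\in\mathbb R^d$, define the tangential shift
$$
\tau_\zeta(x)=\sigma'+y(x)n(\sigma'),\qquad \sigma'=\gamma(\gamma(x)+\zeta).
$$
It preserves $y$. Let $u_\infty$ be a constant vector, equal to zero unless $\Omega$ is exterior.

**Hypothesis $(A_s)$.** The datum $u^{\rm in}\in u_\infty+H^s(\Omega)$ is divergence free and tangent to $\Gamma$. For some $h_0>0$, the map $\zeta\mapsto u^{\rm in}\circ\tau_\zeta\in H^s(\Omega_{h_0})$ is real-analytic near $0$.

In the half-space, the last condition reads
$$
\|\partial_{x'}^\alpha u^{\rm in}\|_{H^s(\{0<x_d<h_0\})}\le M^{|\alpha|+1}\alpha!\qquad\text{for all }\alpha\in\mathbb N^{d-1}.
$$

Let $u^E\in C([0,T_0];u_\infty+H^s)$ be the classical local Euler solution with datum $u^{\rm in}$, and let $e=u^E|_\Gamma$. Fix a smooth $\theta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. For a profile $U(t,\sigma,\eta)$, with $\sigma\in\Gamma$ and $\eta\ge0$, write
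$$
\delta=\sqrt{\nu t},\qquad [U](t,x)=U\big(t,\gamma(x),y(x)/\delta\big).
$$

**Theorem.** *Assume $(A_s)$ for an integer $s\ge4$, and put $K=s-3$. There are constants $T,h,C>0$, fields $u_0=u^E$ and $u_k\in L^\infty(0,T;H^{s-k})$ for $1\le k\le K$, and profiles $b_0,\dots,b_K$, all independent of $\nu$, with the following properties.*

1. *The $b_k$ are analytic in $(t,\sigma)$, including at $t=0$, and have Gaussian decay in $\eta$. The field $e+b_0(t,\sigma,\xi/\sqrt t)$ solves Prandtl's equations with normal variable $\xi$, and $b_0|_{t=0}=-u^{\rm in}(\sigma)\operatorname{erfc}(\eta/2)$.*

2. *For each $0<\nu\le1$, (NS) has a unique bounded solution $u^\nu$ on $[0,T]$ with $u^\nu-u_\infty\in C_tL^2$ and $\nabla u^\nu\in L^2_tL^2\cap L^1_tL^\infty$. If $u_\infty=0$, it coincides with every Leray–Hopf solution.*

3. *The remainder*
$$
r^\nu=u^\nu-\sum_{k=0}^K\delta^k\big(u_k+\theta(y/h)[b_k]\big)
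$$
*satisfies, for $0<t\le T$,*
$$
\|r^\nu(t)\|_{L^\infty}+\delta\|\nabla r^\nu(t)\|_{L^\infty}\le C\delta^{K+1/2},\qquad \|r^\nu(t)\|_{L^2}\le C\delta^{K+1}. \tag{1.1}
$$

Since $K\ge1$, estimating the terms with $k\geq1$ gives at once
$$
\|u^\nu-u^E-\theta(y/h)[b_0]\|_{L^2\cap L^\infty}\le C\sqrt{\nu t},\qquad
\partial_nu^\nu|_\Gamma=\frac{u^{\rm in}+O(t)}{\sqrt{\pi\nu t}}+O(1).
$$
It also gives the exact inviscid rate, for $2\le q<\infty$:
$$
\|u^\nu(t)-u^E(t)\|_{L^q}=(\nu t)^{1/(2q)}\|b_0(t)\|_{L^q(\Gamma\times\mathbb R_+)}+O(\sqrt{\nu t}).
$$

### 1.3 What is new

* **No normal analyticity.** For example, $u^{\rm in}=\nabla^\perp(e^{-x_1^2}\psi(x_2))$ is allowed for every $\psi\in H^5(\mathbb R_+)$ with $\psi(0)=0$. This answers the question of [BNNT] for viscosity-independent data. To our knowledge, even the $L^2$ inviscid limit for compatible half-plane data of this class is new.
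* **Curved walls in three dimensions.** We know of no earlier unconditional no-slip inviscid limit for the nonlinear equations in such domains without symmetry. The theorem includes the impulsive start of any analytic body, since the potential flow around it satisfies $(A_s)$ for all $s$.
* **Higher accuracy.** The hypothesis of [ACS] implies $(A_6)$. Under it, our uniform error is $O(\nu t)$ after first-order correctors and $O((\nu t)^{7/4})$ after third-order correctors, in place of $O(\sqrt\nu)$.

As in the main theorem of [ACS], the result is local in time and the datum does not depend on $\nu$. We do not treat data that already contain a boundary layer, or the rough interior data of [HWYZ, WYZ].

### 1.4 Method and sources

We measure analyticity along the surfaces $\{y=\text{const}\}$ *as transported by the Euler flow*. In Euler's Lagrangian coordinates the main transport term disappears. The remaining normal velocity is $O(\delta)$, and maximal regularity for the Stokes operator absorbs it. Only one tangential derivative is then lost.

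Several ingredients have precedents. Directional analyticity in Lagrangian variables comes from [CKV]. The view of Euler as an analytic ODE comes from [EM, BB, Sh]. Encoding analyticity by localized shifts is the "parameter trick" of [An, EPS]. Our weighted norms are of the usual Cauchy–Kovalevskaya type, compare [BG, SC]. Expansions in the variable $y/\sqrt{\nu t}$ go back to Blasius [Bl], and appear for vortex patches in [Su].

## 2. Preliminaries

Let $\mathbb P$ be the Leray projection on $L^2(\Omega)$, and let $\mathbb Q=I-\mathbb P$ be the projection onto gradients. Set
$$
D_t=\partial_t+u^E\cdot\nabla,\qquad L=L^2\cap L^6,\qquad \mathcal W=H^2\cap W^{2,6},\qquad Z^m=H^m+W^{m,\infty}.
$$
For $m\ge2$, $Z^m$ is a Banach algebra, embeds in $C_b^{m-2}$, and multiplies $H^j$ and $Z^j$ for $j\le m$. Also $H^1\subset L$ and $Z^1\subset L+L^\infty$, so $Z^3$ multiplies $\mathcal W$. Constants never depend on $\nu$.

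We use the following classical facts.

**(F1) Euler flow** (see [EM, BB], and [Ki] for exterior domains). The solution $u^E$ satisfies $D_tu^E=\mathbb Q(u^E\cdot\nabla u^E)$. Its flow $X(t)$ consists of volume-preserving diffeomorphisms of $\overline\Omega$, and $X-\mathrm{id}-tu_\infty\in C^1_tH^s$.

**(F2) Div–curl regularity** ([BB], and localization for unbounded domains). For $m\ge1$, finiteness of the right side implies $g\in H^m$ and
$$
\|g\|_{H^m}\le C\big(\|g\|_{L^2}+\|\operatorname{curl}g\|_{H^{m-1}}+\|\operatorname{div}g\|_{H^{m-1}}+\|g\cdot n\|_{H^{m-1/2}(\Gamma)}\big).
$$

**(F3) Maximal regularity** ([GS, FKS]). The projection $\mathbb P$ is bounded on $L$. For $F\in L^6(0,1;\mathbb PL)$, the problem
$$
\partial_tW-\mathbb P\Delta W=F,\qquad \mathbb PW=W,\qquad W|_\Gamma=0,\qquad W(0)=0
$$
has a unique solution satisfying $\|\partial_tW\|_{L^6_tL}+\|W\|_{L^6_t\mathcal W}\le C\|F\|_{L^6_tL}$.

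**(F4) Hardy's inequality.** Averaging along normals, $f\mapsto y^{-1}\int_0^yf$, is bounded on $L^q(\Omega_h)$ for $1<q\le\infty$.

For a map $Y$, write $A=(DY)^{-1}$ and $B=(\det DY)A$. If $Y$ is a bi-Lipschitz diffeomorphism of $\overline\Omega$, then $g\mapsto DY^T(g\circ Y)$ is a bijection of gradients. By duality, the Piola transform $g\mapsto B(g\circ Y)$ is a bijection of $\mathbb PL^2$. It also preserves the condition $\operatorname{div}g=0$.

Put $S=(Dn)\circ\gamma$ and $J=\det(I+yS)$. Call a function *geometric* if it is bounded and holomorphic on a complex neighbourhood of $\overline{\Omega_{2h}}$ of fixed width. Fix $h\le h_0/2$ so small that $y$, $n$, $\gamma-\mathrm{id}$, $S$ and $J^{-1}$ are geometric.

For geometric $c$, the series $c\circ Y=\sum_\alpha\partial^\alpha c\,(Y-\mathrm{id})^\alpha/\alpha!$ shows that $Y\mapsto c\circ Y\in Z^s(\Omega_h)$ is holomorphic for $Y-\mathrm{id}$ small in $Z^s$.

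## 3. Analyticity along the Euler flow

Define
$$
\Phi_\zeta(a)=\tau_{\theta(y(a)/2h)\zeta}(a)\quad\text{on }\Omega_{2h},\qquad \Phi_\zeta(a)=a\quad\text{elsewhere}.
$$
For small real $\zeta$, this is a diffeomorphism of $\overline\Omega$ that preserves $y$ and equals $\tau_\zeta$ on $\Omega_h$. The map $\zeta\mapsto\Phi_\zeta\in\mathrm{id}+Z^s$ is holomorphic near $0$.

The map $\zeta\mapsto u^{\rm in}\circ\Phi_\zeta\in u_\infty+H^s$ also extends holomorphically. Indeed, if $u^{\rm in}\circ\tau_\zeta=\sum c_\alpha\zeta^\alpha$, then
$$
u^{\rm in}\circ\Phi_\zeta=u^{\rm in}+\sum_{\alpha\ne0}\theta(y/2h)^{|\alpha|}c_\alpha\zeta^\alpha,
$$
and $\|\theta^j\|_{C^s}\le Cj^s$.

**Lemma 1.** *The map $Y(t,\zeta)=X(t)\circ\Phi_\zeta$ extends holomorphically to a neighbourhood of $0\in\mathbb C^{1+d}$, with $Y\in\mathrm{id}+Z^s$ and $\partial_tY\in u_\infty+H^s$. For $1\le m\le s$, there is a holomorphic family $\mathbb P^\sharp(t,\zeta)$ of bounded operators on $H^m$ such that $(\mathbb Pf)\circ Y=\mathbb P^\sharp(f\circ Y)$ for real parameters.*

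*Proof.* First let $Y$ be any complex map with $Y-\mathrm{id}$ small in $Z^s$. Define
$$
\mathcal L_YG=\Big(\mathbb P(DY^TG),\ \mathbb Q(BG),\ DG\,A-(DG\,A)^T,\ \operatorname{tr}(DG\,A),\ G\cdot n(Y)|_\Gamma\Big).
$$
This is a bounded operator from $H^m$ to the Hilbert space
$$
L^2\times L^2\times H^{m-1}\times H^{m-1}\times H^{m-1/2}(\Gamma),
$$
and it depends holomorphically on $Y$. By (F2), $\mathcal L_{\rm id}$ is bounded below, so it has a bounded left inverse $\Lambda$. Hence $\Lambda_Y=(\Lambda\mathcal L_Y)^{-1}\Lambda$ is a holomorphic left inverse of $\mathcal L_Y$ near the identity.

Now suppose that $Y$ is also a real diffeomorphism of $\overline\Omega$. Let $f\in L^2$ have $\operatorname{div}f\in H^{m-1}$ and $f\cdot n\in H^{m-1/2}$. Then $\mathbb Qf$ is a gradient with the same divergence and normal trace as $f$, so it lies in $H^m$. Moreover $f-\mathbb Qf\in\mathbb PL^2$. Computing $\mathcal L_Y((\mathbb Qf)\circ Y)$ therefore gives
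$$
(\mathbb Qf)\circ Y=\Lambda_Y\big(0,\ \mathbb Q(B\,f\circ Y),\ 0,\ (\operatorname{div}f)\circ Y,\ (f\cdot n)\circ Y\big). \tag{3.1}
$$

Take $m=s$ and $f=u^E\cdot\nabla u^E$. Here $\operatorname{div}f=\operatorname{tr}\big((Du^E)^2\big)$, and $f\cdot n=-u^E\cdot(Dn)u^E$ on $\Gamma$. By (F1), for real parameters the pair $Y=Y(t,\zeta)$, $V=u^E\circ Y$ solves
$$
\dot Y=V,\qquad \dot V=\Lambda_Y\Big(0,\ \mathbb Q(B\,DV\,A\,V),\ 0,\ \operatorname{tr}\big((DV\,A)^2\big),\ -V\cdot Dn(Y)V\Big).
$$
The right side is holomorphic on an open subset of $(\mathrm{id}+Z^s)\times(u_\infty+H^s)$. The initial value $(\Phi_\zeta,u^{\rm in}\circ\Phi_\zeta)$ is holomorphic in $\zeta$. The existence and uniqueness theorem for holomorphic ODEs in Banach spaces gives the first assertion.

For the second, put $F=f\circ Y$ in (3.1). The last two entries become $\operatorname{tr}(DF\,A)$ and $F\cdot n(Y)$, which are bounded linear in $F\in H^m$ and holomorphic in $Y$. ∎

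From now on $Y=Y(t,\zeta)$ and
$$
f^\sharp(t,\zeta)=f(t)\circ Y(t,\zeta).
$$
For a function space $E$ on $\Omega$ or $\Omega_h$, write $f\in\mathrm{Hol}(E)$ if $f^\sharp$ extends holomorphically to a neighbourhood of $(t,\zeta)=0$ with values in $E$. We shrink such neighbourhoods finitely many times, always independently of $\nu$. Identities between holomorphic functions need only be checked for real parameters.

Lemma 1 shows that $u^E-u_\infty\in\mathrm{Hol}(H^s)$ and that $\mathbb P$ preserves $\mathrm{Hol}(H^m)$. The chain rule gives
$$
(Df)^\sharp=Df^\sharp A,\qquad (D_tf)^\sharp=\partial_tf^\sharp,\qquad \partial_t(Bg^\sharp)=B\,(D_tg-g\cdot\nabla u^E)^\sharp. \tag{3.2}
$$
In particular, these classes obey the usual Sobolev rules for products and spatial derivatives.

On $\Omega_h$, the value $f^\sharp(t,\zeta)(a)$ depends only on $t$, $\gamma(a)+\zeta$ and $y(a)$. Thus tangential derivatives are parameter derivatives:
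$$
P\nabla f^\sharp=(D\gamma)^T\nabla_\zeta f^\sharp\qquad\text{on }\Omega_h. \tag{3.3}
$$

### Boundary functions and profiles

Let
$$
\Gamma_r=\{\sigma+\zeta:\sigma\in\Gamma,\ \zeta\in\mathbb C^d,\ |\zeta|<r\},\qquad \Sigma=\{\eta\neq0:|\arg\eta|<\pi/8\}.
$$
We use three classes of real functions, defined for small $t$.

* $\mathcal B_\infty$ consists of the $g(t,\sigma)$ that have a bounded holomorphic extension to $\{|t|<r\}\times\Gamma_r$ for some $r>0$.
* $\mathcal B$ consists of those for which, in addition, $\sup_{|t|,|\zeta|<r}|g(t,\sigma+\zeta)|$ belongs to $L^2(\Gamma)$.
* $\mathcal P$ consists of the $U(t,\sigma,\eta)$ that have a holomorphic extension to some $\{|t|<r\}\times\Gamma_r\times\Sigma$ with the following property. For each $j\ge0$ there are $r',\mu>0$ such that
$$
\sup_{|t|,|\zeta|<r',\ \eta\in\Sigma}e^{\mu|\eta|^2}|\partial_\eta^jU(t,\sigma+\zeta,\eta)|\ \in\ (L^2\cap L^\infty)(\Gamma).
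$$

On extensions, the surface gradient $\nabla_\Gamma$ means $P(z)\nabla_z$. The class $\mathcal P$ is an algebra. It is stable under $\partial_t$, $\nabla_\Gamma$, $\partial_\eta$, $\int_\eta^\infty$, and multiplication by $\eta$ or by $\mathcal B_\infty$. Its traces at $\eta=0$ belong to $\mathcal B$.

**Lemma 2.** *All spaces in this lemma are taken on $\Omega_h$.*

*(a) Restriction to $\Gamma$ maps $\mathrm{Hol}(Z^2)$ into $\mathcal B_\infty$ and $\mathrm{Hol}(H^2)$ into $\mathcal B$.*

*(b) The map $g\mapsto g(t,\gamma(x))$ sends $\mathcal B_\infty$ into $\mathrm{Hol}(Z^s)$ and $\mathcal B$ into $\mathrm{Hol}(H^s)$.*

*(c) Let $U\in\mathcal P$. For small real $t>0$, $[U]^\sharp$ is holomorphic in $\zeta$ on a fixed ball, and*
$$
|[U]^\sharp(a)|\le\omega(\gamma(a))\,e^{-y(a)/\delta}
$$
*for a fixed $\omega\in(L^2\cap L^\infty)(\Gamma)$.*

*Proof.* (a) For $\sigma\in\Gamma$, set
$$
H(t,\sigma+\zeta)=f^\sharp(t,\zeta)(\sigma),\qquad \Xi(t,\sigma+\zeta)=(Y(t,\zeta)-\Phi_\zeta)(\sigma).
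$$
These definitions are consistent for real parameters. If two complex balls with real centres meet, their intersection is convex and contains a real open set. Hence $H$ and $\Xi$ are well-defined bounded holomorphic functions on some $\{|t|<r\}\times\Gamma_r$, and $\Xi=O(|t|)$.

For small $t$ and $z\in\Gamma_{r/2}$, the contraction principle solves $\psi+\Xi(t,\psi)=z$. The solution is holomorphic, and $\psi(t,z)=z+O(|t|)$. For real $t$ it equals $X(t)^{-1}$ on $\Gamma$. So $H(t,\psi(t,z))$ extends $f|_\Gamma$.

If $f\in\mathrm{Hol}(H^2)$, the Taylor series of $f^\sharp|_\Gamma$ converges absolutely in $L^2(\Gamma)$. This gives the required $L^2$ majorant.

(b) Expand
$$
g(t,\gamma\circ Y)=\sum_\alpha(\partial_z^\alpha g)(t,\gamma)\,\frac{(\gamma\circ Y-\gamma)^\alpha}{\alpha!}.
$$
By Cauchy's estimates, $(\partial^\alpha_zg)(t,\gamma)$ has norm at most $C^{|\alpha|+1}\alpha!$ in $W^{s,\infty}$, respectively $H^s$. The series converges because $\gamma\circ Y-\gamma$ is small in $Z^s$.

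(c) The function $y\circ Y$ vanishes on $\Gamma$, and its normal derivative is uniformly close to $1$. Thus $|y\circ Y-y|\le y/4$, so $(y\circ Y)/\delta\in\Sigma$. Also $\gamma\circ Y$ is close to $\gamma$. The formula $[U]^\sharp=U(t,\gamma\circ Y,(y\circ Y)/\delta)$ now gives the claim. ∎

## 4. The outer and inner equations

**Lemma 3.** *Let $k\ge1$, $3\le m\le s-1$ and $f\in\mathrm{Hol}(H^m)$. There are $v=\mathbb Pv$ and $\nabla p$ in $\mathrm{Hol}(H^m)$ such that*
$$
(tD_t+\tfrac k2)v+t\,v\cdot\nabla u^E+\nabla p=f.
$$

*Proof.* For $g\in\mathrm{Hol}(H^m)$, define $\mathcal Tg$ by
$$
\big(B(\mathcal Tg)^\sharp\big)(t,\zeta)=\int_0^1\lambda^{k/2-1}(Bg^\sharp)(\lambda t,\zeta)\,d\lambda.
$$
More precisely, the formula at $\zeta=0$ is the definition. It follows for real $\zeta$ by applying the time-independent Piola transform of $\Phi_\zeta$. Thus $\mathcal T$ preserves both $\mathrm{Hol}(H^m)$ and $\mathbb PL^2$. By (3.2),
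$$
(tD_t+\tfrac k2)\mathcal Tg-t\,\mathcal Tg\cdot\nabla u^E=g.
$$
It therefore suffices to solve
$$
v=\mathcal T\mathbb P(f-2t\,v\cdot\nabla u^E).
$$
In the norm $\sup_{|t|,|\zeta|<r}\|v^\sharp\|_{H^m}$, the operators $\mathcal T$, $\mathbb P$ and $v\mapsto v\cdot\nabla u^E$ are bounded uniformly for small $r$. The factor $t$ makes the equation a contraction when $r$ is small. ∎

For tangent fields $U,V$ depending on $(t,\sigma,\eta)$, put
$$
\mathcal H_k=t\partial_t+\tfrac k2-\tfrac12\eta\partial_\eta-\partial_\eta^2,\qquad
\mathcal N(U,V)=P(U\cdot\nabla_\Gamma)V-\Big(\int_0^\eta\operatorname{div}_\Gamma U\,d\eta'\Big)\partial_\eta V.
$$

**Lemma 4.** *Let $k\ge0$ and $\iota\in\{0,1\}$. Let $g\in\mathcal B$, $F\in\mathcal P$ and $E\in\mathcal B+\mathcal P$ be tangent fields. There is a tangent field $U\in\mathcal P$ such that*
$$
\mathcal H_kU+t\big(\mathcal N(E,U)+\mathcal N(U,E)+\iota\,\mathcal N(U,U)\big)=F,\qquad U|_{\eta=0}=g. \tag{4.1}
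$$

*Proof.* Choose $r\le1$ and $\mu\le1/16$ small enough for the data. Write $|G|_\mu=\sup_{\eta\in\Sigma}e^{\mu|\eta|^2}|G|$.

*Step 1: inverting $\mathcal H_k$.* Let
$$
\mathsf K(\lambda,\eta,\xi)=(4\pi\lambda)^{-1/2}\big(e^{-(\eta-\xi)^2/4\lambda}-e^{-(\eta+\xi)^2/4\lambda}\big),
$$
and set
$$
\mathcal EG(t,z,\eta)=\int_0^1\lambda^{(k-1)/2}\int_0^\infty\mathsf K(1-\lambda,\eta,\sqrt\lambda\,\xi)\,G(\lambda t,z,\xi)\,d\xi\,d\lambda.
$$
As a function of $(\lambda,\xi)$, the expression $\lambda^{k/2}\mathcal EG(\lambda t,z,\xi/\sqrt\lambda)$ is the Duhamel solution of the Dirichlet heat equation with source $\lambda^{k/2-1}G(\lambda t,z,\xi/\sqrt\lambda)$. Hence $\mathcal H_k\mathcal EG=G$ and $\mathcal EG|_{\eta=0}=0$.

The inner integral is holomorphic in $\eta$. For $\eta\in\Sigma$, rotate its contour to the ray through $\eta$. For $\eta,\xi$ on a common ray of $\Sigma$ and $j=0,1$, we have
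$$
|\partial_\eta^j\mathsf K(\lambda,\eta,\xi)|\le C\lambda^{-(1+j)/2}e^{-2\mu(|\eta|-|\xi|)^2/\lambda}.
$$
Moreover,
$$
\int_{\mathbb R}\exp\Big(-\frac{2\mu(|\eta|-\sqrt\lambda\,\xi)^2}{1-\lambda}-\mu\xi^2\Big)d\xi
=\sqrt{\frac{\pi(1-\lambda)}{\mu(1+\lambda)}}\;e^{-2\mu|\eta|^2/(1+\lambda)}.
$$
Since $2/(1+\lambda)\ge1+(1-\lambda)/2$, it follows that
$$
e^{\mu|\eta|^2}|\partial_\eta^j\mathcal EG|\le C\int_0^1\lambda^{-1/2}(1-\lambda)^{-j/2}e^{-\mu(1-\lambda)|\eta|^2/2}\,|G(\lambda t,z)|_\mu\,d\lambda. \tag{4.2}
$$

*Step 2: weighted estimates.* For $\sigma\in\Gamma$ and $\beta\ge1$, put
$$
\mathcal D_\sigma=\{(t,\sigma+\zeta):|\zeta|+\beta|t|<r\},\qquad
\kappa=\frac{\beta|t|}{r-|\zeta|},\qquad
N_\sigma(G)=\sup_{\mathcal D_\sigma}(1-\kappa)^{1/4}|G|_\mu.
$$
Also put
$$
\mathfrak p(U)=|U|_\mu+|\partial_\eta U|_\mu,\qquad \mathfrak q(U)=|U|_\mu+|\eta\partial_\eta U|_\mu+|\nabla_zU|_\mu.
$$
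We claim that on $\mathcal D_\sigma$, with $C$ independent of $\beta$ and $\sigma$,
$$
\mathfrak p(\mathcal EG)\le CN_\sigma(G),\qquad |t|\,\mathfrak q(\mathcal EG)\le C\beta^{-1}(1-\kappa)^{-1/4}N_\sigma(G). \tag{4.3}
$$
The first bound follows from (4.2) and $(1-\lambda\kappa)^{-1/4}\le(1-\lambda)^{-1/4}$.

For the term $\eta\partial_\eta\mathcal EG$, use instead $(1-\lambda\kappa)^{-1/4}\le(1-\kappa)^{-1/4}$ and
$$
\sup_{\rho>0}\ \rho\int_0^1\lambda^{-1/2}(1-\lambda)^{-1/2}e^{-\mu(1-\lambda)\rho^2/2}\,d\lambda<\infty.
$$
For the term $\nabla_z\mathcal EG=\mathcal E\nabla_zG$, Cauchy's estimate with radius $(r-|\zeta|)(1-\kappa)/2$ gives
$$
|\nabla_zG|_\mu\le C(r-|\zeta|)^{-1}(1-\kappa)^{-5/4}N_\sigma(G).
$$
Now use $\int_0^1\lambda^{-1/2}(1-\lambda\kappa)^{-5/4}d\lambda\le C(1-\kappa)^{-1/4}$. Since $|t|\le(r-|\zeta|)/\beta$, this proves (4.3).

*Step 3: the fixed point.* Seek $U=ge^{-\eta^2}+\mathcal EG$, with $G$ holomorphic on $(\bigcup_\sigma\mathcal D_\sigma)\times\Sigma$. Equation (4.1) becomes
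$$
G=F-\mathcal H_k(ge^{-\eta^2})-t\big(\mathcal N(E,U)+\mathcal N(U,E)+\iota\,\mathcal N(U,U)\big). \tag{4.4}
$$
Directly from the definition of $\mathcal N$,
$$
|\mathcal N(E,U)|_\mu+|\mathcal N(U,E)|_\mu\le C\mathfrak q(U),\qquad
|\mathcal N(U,V)|_\mu\le C\big(\mathfrak p(U)\mathfrak q(V)+\mathfrak q(U)\mathfrak p(V)\big).
$$
Choose $\omega\in(L^2\cap L^\infty)(\Gamma)$, independent of $\beta$, such that $\omega(\sigma)$ bounds both $|F-\mathcal H_k(ge^{-\eta^2})|_\mu$ and $(\mathfrak p+\mathfrak q)(ge^{-\eta^2})$ on $\mathcal D_\sigma$.

Consider the set of $G$ with $N_\sigma(G)\le2\omega(\sigma)$ for all $\sigma$. On it, (4.3) bounds the last term of (4.4) in $N_\sigma$ by $C\beta^{-1}(1+\|\omega\|_\infty)\omega(\sigma)$. Its Lipschitz constant for the norm $\sup_\sigma N_\sigma$ is at most $C\beta^{-1}(1+\|\omega\|_\infty)$. For large $\beta$, (4.4) therefore has a fixed point. The iteration preserves reality and tangency on $\Gamma$.

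By (4.3), $U$ satisfies the bounds defining $\mathcal P$ for $j=0,1$. Equation (4.1) expresses $\partial_\eta^2U$ through terms with at most one $\eta$-derivative. Differentiating it gives the bounds for every $j$ by induction, using Cauchy's estimates in $(t,z)$ and decreasing $r$ and $\mu$. ∎

## 5. The approximate solution

**Proposition 5.** *There are $T_1,r,M>0$ and a field $u^a=u^E+v+b$ such that*
$$
\operatorname{div}v=\operatorname{div}b=0,\qquad u^a|_\Gamma=0,\qquad \|u^a(t)-u^{\rm in}\|_{L^2}\to0\ \text{ as }t\to0,
$$
*and*
$$
\partial_tu^a+u^a\cdot\nabla u^a-\nu\Delta u^a+\nabla p^a=R.
$$
*For $0<t\le T_1$, the fields $v^\sharp,b^\sharp,R^\sharp$ are holomorphic in $|\zeta|<2r$. The field $b^\sharp$ vanishes for $y\ge h$, and*
$$
|v^\sharp|+|\nabla v^\sharp|\le M\delta,\qquad |b^\sharp|+\delta|\nabla b^\sharp|\le Me^{-y/\delta},\qquad \|R^\sharp\|_L\le M\nu\delta^{K-1}. \tag{5.1}
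$$

*Proof.* We write $f=O_\sharp(\delta^j)$ if, for small $t>0$, $f^\sharp$ is holomorphic in $\zeta$ on a fixed ball and $\|f^\sharp\|_L\le C\delta^j$ there. For functions defined only near $\Gamma$, the norm is taken on $\Omega_h$.

*Step 1: the ansatz.* For a tangent field $\Psi(\sigma,y)$ in normal coordinates, define
$$
\mathcal C\Psi=J^{-1}\big((I+yS)\partial_y\Psi-(\operatorname{div}_\Gamma\Psi)\,n\big).
$$
This field is divergence free. Indeed, it is the Piola image of the divergence-free field $(\partial_y\Psi,-\operatorname{div}_\Gamma\Psi)$ on $\Gamma\times\mathbb R_+$.

Define a transported cutoff by $\chi(t,X(t,a))=\theta(y(a)/h)$. Then
$$
D_t\chi=0,\qquad \chi^\sharp=\theta(y/h),\qquad \chi\in\mathrm{Hol}(Z^s).
$$
For tangent profiles $U_0,\dots,U_K\in\mathcal P$, to be chosen below, set
$$
\Psi_k=-\int_\eta^\infty U_k\,d\eta',\qquad \Psi=\sum_{k=0}^K\delta^{k+1}[\Psi_k],\qquad b=\mathcal C(\chi\Psi).
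$$
Near $\Gamma$, the field $b$ equals
$$
b_*=\mathcal C\Psi=\sum_{k=0}^K\delta^kJ^{-1}\big((I+yS)[U_k]-\delta[\operatorname{div}_\Gamma\Psi_k]\,n\big). \tag{5.2}
$$
To cancel its normal trace, put
$$
\ell_{k+1}=-\mathcal C\big(\chi\,\Psi_k(t,\gamma(x),0)\big).
$$
By Lemma 2(b), $\ell_{k+1}\in\mathrm{Hol}(H^{s-1})$. We will take
$$
v=\sum_{k=1}^{K+1}\delta^ku_k,\qquad \bar u=u^E+v,\qquad u_{K+1}=\ell_{K+1},
$$
where $u_k\in\mathrm{Hol}(H^{s-k})$ and $u_k-\ell_k\in\mathbb PL^2$ for $1\le k\le K$. In particular, $u_1,\dots,u_{K+1}\in\mathrm{Hol}(H^3)$.

Then $u^a$ vanishes on $\Gamma$ provided that, for $0\le k\le K$,
$$
U_k|_{\eta=0}=-Pu_k|_\Gamma,\qquad u_{k+1}\cdot n|_\Gamma=\operatorname{div}_\Gamma\Psi_k|_{\eta=0}. \tag{5.3}
$$
The second condition holds by the choice of $\ell_{k+1}$.

Multiply (NS) by $t$ and use $\nu t=\delta^2$. For $1\le k\le K$, the outer equation at order $\delta^k$ is
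$$
(tD_t+\tfrac k2)u_k+t\,u_k\cdot\nabla u^E+\nabla p_k=\Delta u_{k-2}-t\sum_{i=1}^{k-1}u_i\cdot\nabla u_{k-i}, \tag{5.4}
$$
with $u_{-1}=0$. With an inner pressure $\Pi=\sum_{k=0}^K\delta^{k+1}[\Pi_k]$, $\Pi_k\in\mathcal P$, the inner part of the equation is
$$
\mathcal I=(t\partial_t-\delta^2\Delta)b_*+t\big((\bar u+b_*)\cdot\nabla b_*+b_*\cdot\nabla\bar u\big)+\nabla\Pi.
$$

*Step 2: expanding $\mathcal I$.* We have
$$
t\partial_t(\delta^k[U])=\delta^k\big[(t\partial_t+\tfrac k2-\tfrac12\eta\partial_\eta)U\big],\qquad
\nabla[U]=\delta^{-1}n[\partial_\eta U]+(I+yS)^{-1}[\nabla_\Gamma U]. \tag{5.5}
$$
So each component of $\mathcal I$ is a finite sum of terms $\delta^if[U]$, with $i\ge-1$ and $U\in\mathcal P$. Here $f$ is a geometric function, possibly multiplied by a component of $u_k$ with $k\le i+1$, or of $\nabla u_k$ with $k\le i$.

If $i>K$, then $f^\sharp$ is bounded, and the term is $O_\sharp(\delta^{K+1})$ by Lemma 2(c).

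If $i\le K$, put $m=K+1-i$. Since $s=K+3$, we have $f\in\mathrm{Hol}(Z^{s-1-i})=\mathrm{Hol}(Z^{m+1})$ on $\Omega_h$. Write
$$
f=\sum_{j<m}y^jf_j(t,\gamma(x))+\tilde f,\qquad f_j=\frac{\partial_n^jf|_\Gamma}{j!}.
$$
By Lemma 2(a,b), $f_j\in\mathcal B_\infty$ and $\tilde f\in\mathrm{Hol}(Z^{m+1})$. All spatial derivatives of $\tilde f^\sharp$ of order less than $m$ vanish on $\Gamma$, because they do for real parameters. Therefore
$$
y^{-m}|\tilde f^\sharp|\le y^{-1}\int_0^y|\partial_n^m\tilde f^\sharp|.
$$
The right side is bounded in $L+L^\infty$ by (F4). Lemma 2(c) bounds $y^m[U]^\sharp$ by $C\delta^m$ in $L\cap L^\infty$. Hence
$$
\delta^if[U]=\sum_{j<m}\delta^{i+j}[\eta^jf_jU]+O_\sharp(\delta^{K+1}).
$$
Thus the formal Taylor expansion in $y=\delta\eta$ is valid:
$$
\mathcal I=\sum_{k=-1}^K\delta^k[\mathcal I_k]+O_\sharp(\delta^{K+1}),\qquad \mathcal I_k\in\mathcal P. \tag{5.6}
$$

*Step 3: choosing the profiles.* First, $\mathcal I_{-1}=t(e\cdot n)\partial_\eta U_0=0$.

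By (5.2) and (5.3), the coefficient of $\delta^{k+1}$ in $(\bar u+b_*)\cdot n$ is
$$
-\int_0^\eta\operatorname{div}_\Gamma U_k\,d\eta'
$$
plus terms involving only $u_0,\dots,u_k$ and $U_0,\dots,U_{k-1}$. For $k=0$, the additional term is $\eta\,n\cdot\partial_nu^E|_\Gamma=-\eta\operatorname{div}_\Gamma e$. This coefficient is the only place where $u_{k+1}$ enters $\mathcal I_k$. Collecting the terms that contain $U_k$ or $\Pi_k$ by means of (5.5), we find
$$
\begin{aligned}
P\mathcal I_0&=\mathcal H_0U_0+t\big(\mathcal N(e,U_0)+\mathcal N(U_0,e)+\mathcal N(U_0,U_0)\big),\\
P\mathcal I_k&=\mathcal H_kU_k+t\big(\mathcal N(e+U_0,U_k)+\mathcal N(U_k,e+U_0)\big)-F_k&&(k\ge1),\\
n\cdot\mathcal I_k&=\partial_\eta\Pi_k-G_k&&(k\ge0).
\end{aligned}\tag{5.7}
$$
Here $F_k\in\mathcal P$ is tangent and depends only on $u_0,\dots,u_k$ and on $(U_j,\Pi_j)$ for $j<k$. The function $G_k\in\mathcal P$ depends on these and on $U_k$.

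Start with $u_0=u^E$. For $k=0,\dots,K$, proceed as follows.

1. Use Lemma 4 to solve $P\mathcal I_k=0$ with $U_k|_{\eta=0}=-Pu_k|_\Gamma$. This trace and $e$ belong to $\mathcal B$ by Lemma 2(a).
2. Put $\Pi_k=-\int_\eta^\infty G_k\,d\eta'$, so that $\mathcal I_k=0$.
3. If $k<K$, use Lemma 3 to solve (5.4) at order $k+1$ for $u_{k+1}-\ell_{k+1}$. The source, including the terms containing $\ell_{k+1}$, belongs to $\mathrm{Hol}(H^{s-k-1})$.

By (5.6), we obtain $\mathcal I=O_\sharp(\delta^{K+1})$.

*Step 4: the residual.* Let $p^E$ be the Euler pressure and take
$$
p^a=p^E+t^{-1}\Big(\sum_{k=1}^K\delta^kp_k+\chi\Pi\Big).
$$
Then $tR$ is the sum of $\chi\mathcal I$, outer terms and cutoff terms.

By (5.4), the outer terms are
$$
\delta^{K+1}\big(t\partial_t+\tfrac{K+1}2\big)u_{K+1}+t\sum_{i+j>K}\delta^{i+j}u_i\cdot\nabla u_j-\sum_{k\ge K-1}\delta^{k+2}\Delta u_k.
$$
Each coefficient belongs to $\mathrm{Hol}(H^1)$, so the sum is $O_\sharp(\delta^{K+1})$.

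The cutoff terms contain $\chi(1-\chi)$ or a derivative of $\chi$. After substituting $\partial_t\chi=-u^E\cdot\nabla\chi$, they have the form $\delta^if[U]$ with $i\ge-1$. Third derivatives of $\chi$ occur only linearly, from $\Delta b$, and all other factors of $f$ lie in $\mathrm{Hol}(Z^2)$. Thus $f\in\mathrm{Hol}(Z^1)$. Since $f^\sharp$ is supported in $h/2\le y\le h$, Lemma 2(c) shows that these terms are $O_\sharp(\delta^j)$ for every $j$.

Hence $tR=O_\sharp(\delta^{K+1})$, which is the last bound in (5.1). The other two bounds and the initial condition follow from $u_k\in\mathrm{Hol}(H^3)$ for $k\ge1$, from (5.5), and from Lemma 2(c). ∎

## 6. Stability

**Proposition 6.** *There is $T>0$ such that, for every $0<\nu\le1$, (NS) has a solution $u^a+w$ on $[0,T]$ with*
$$
\|w(t)\|_L\le C\delta^{K+1},\qquad \|w(t)\|_{L^\infty}+\delta\|\nabla w(t)\|_{L^\infty}\le C\delta^{K+1/2}.
$$

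*Proof.* We seek $w=\mathbb Pw$, vanishing on $\Gamma$ and at $t=0$, such that
$$
D_tw-\nu\Delta w+\nabla q=-R-\mathcal Gw-w\cdot\nabla w,\qquad \mathcal Gw=(v+b)\cdot\nabla w+w\cdot\nabla u^a. \tag{6.1}
$$
In this section $t$ is real, and we assume $T_1,r\le1$. Put
$$
\|F\|_t=\|F\|_{L^6(0,t;L)},\qquad \|W\|_{\mathbb E_t}=\|\partial_tW\|_t+\nu\|W\|_{L^6(0,t;\mathcal W)}.
$$

*Step 1: three inequalities.* If $W(0)=0$ and $\delta=\sqrt{\nu t}$, then
$$
\|W\|_t\le\int_0^t\|\partial_tW\|_{t'}\,dt', \tag{6.2}
$$
$$
\delta\|\nabla W\|_t\le Ct\|W\|_{\mathbb E_t}, \tag{6.3}
$$
$$
\sup_{(0,t)\times\Omega}\big(|W|+\delta|\nabla W|\big)\le Ct^{5/6}\delta^{-1/2}\|W\|_{\mathbb E_t}. \tag{6.4}
$$
For (6.2), extend $\partial_tW$ by zero to negative times. Write $W(\cdot)=\int_0^t\partial_tW(\cdot-\lambda)\,d\lambda$ on $(0,t)$ and apply Minkowski's inequality.

Inequality (6.3) follows from (6.2) and $\delta\|\nabla W\|_L\le C(\|W\|_L+\delta^2\|W\|_{\mathcal W})$.

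For (6.4), extend $W$ to $\mathbb R^d$ by a fixed Sobolev extension operator and set $W'(t',x')=W(tt',\delta x')$. The norm of $W'$ in $W^{1,6}_{t'}L^6\cap L^6_{t'}W^{2,6}$ on $(0,1)\times\mathbb R^d$ is at most $Ct^{5/6}\delta^{-d/6}\|W\|_{\mathbb E_t}$. Since $6>d+2$, the parabolic Sobolev embedding bounds $W'$ and $\nabla W'$ by this norm. Finally, $\delta^{-d/6}\le\delta^{-1/2}$.

*Step 2: the transported Stokes problem.* Consider
$$
D_tw-\nu\Delta w+\nabla q=f,\qquad \mathbb Pw=w,\qquad w|_\Gamma=0,\qquad w(0)=0. \tag{6.5}
$$
For real $\zeta$, put $\widehat W=Bw^\sharp$ and $\Delta_A=\sum_i(\sum_jA_{ji}\partial_j)^2$. Then (6.5) is equivalent to the same three side conditions on $\widehat W$, together with
$$
\mathcal A_\zeta\widehat W:=\mathbb P\big(DY^T(\partial_t-\nu\Delta_A)(B^{-1}\widehat W)\big)=\mathbb P(DY^Tf^\sharp).
$$
Rescale time by $\nu$ in (F3). This shows that $\partial_t-\nu\mathbb P\Delta$ is an isomorphism from the space of such $\widehat W$, normed by $\mathbb E_t$, onto $L^6(0,t;\mathbb PL)$. Its inverse is bounded uniformly for $\nu,t\le1$.

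The operator $\mathcal A_\zeta$ is defined and holomorphic for complex $\zeta$. For $t\le T_1$ and $|\zeta|<2r$, it differs from $\partial_t-\nu\mathbb P\Delta$ by at most $C(T_1+r)$ in norm. Indeed, $DY-I$, $A-I$ and $B^{-1}-I$ are $O(T_1+r)$ in $Z^3$, which multiplies $\mathcal W$. The remaining term, containing the bounded coefficient $\partial_tB^{-1}$, is $O(T_1)$ by (6.2).

Decrease $T_1$ and $r$, and fix them from now on. A Neumann series then inverts $\mathcal A_\zeta$ holomorphically. So (6.5) has a unique solution $w=\mathcal Sf$, and for every real $\zeta$ it is given by
$$
w^\sharp=B^{-1}\mathcal A_\zeta^{-1}\mathbb P(DY^Tf^\sharp).
$$
This formula extends $w^\sharp$ holomorphically wherever $f^\sharp$ extends, and
$$
\|w^\sharp(\zeta)\|_{\mathbb E_t}\le C\|f^\sharp(\zeta)\|_t. \tag{6.6}
$$
By uniqueness, the solutions for different values of $t$ agree.

*Step 3: only a parameter derivative is lost.* Let $W=w^\sharp$ and $|\zeta|<r$. We claim that, at almost every time,
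$$
\|(\mathcal Gw)^\sharp\|_L\le C\big(\|W\|_L+\|\nabla_\zeta W\|_L+\delta\|\nabla W\|_L\big). \tag{6.7}
$$
The terms $v\cdot\nabla w$ and $w\cdot\nabla(u^E+v)$ satisfy this by (5.1) and Lemma 1.

The terms containing $b$ vanish outside $\Omega_h$ after pullback. For any fields $f,g$ we have
$$
(g\cdot\nabla f)^\sharp=(\det DY)^{-1}(Bg^\sharp)\cdot\nabla f^\sharp.
$$
Splitting the gradient into tangential and normal parts and using (3.3), we get
$$
|(g\cdot\nabla f)^\sharp|\le C\big(|g^\sharp|\,|\nabla_\zeta f^\sharp|+|n\cdot Bg^\sharp|\,|\partial_nf^\sharp|\big)\qquad\text{on }\Omega_h. \tag{6.8}
$$
If $g$ is divergence free, so is $Bg^\sharp$. Since $\partial_nn=0$ and $\nabla B$ is bounded, (3.3) then gives
$$
|\partial_n(n\cdot Bg^\sharp)|\le C|P\nabla(Bg^\sharp)|\le C\big(|g^\sharp|+|\nabla_\zeta g^\sharp|\big). \tag{6.9}
$$

Cauchy's estimate and (5.1) give $|\nabla_\zeta b^\sharp|\le Ce^{-y/\delta}$. Integrating (6.9) for $g=b$, starting from $y=h$, yields $|n\cdot Bb^\sharp|\le C\delta$. So (6.8) bounds $b\cdot\nabla w$ as claimed.

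Next integrate (6.9) for $g=w$, starting from $y=0$. By (F4),
$$
\|y^{-1}n\cdot BW\|_{L(\Omega_h)}\le C\big(\|W\|_L+\|\nabla_\zeta W\|_L\big).
$$
Since $y|\partial_nb^\sharp|\le C$, (6.8) also bounds $w\cdot\nabla b$. This proves (6.7).

*Step 4: the fixed point.* Let $\beta$ be large, with $T=r/(2\beta)\le T_1$. Put
$$
\varrho(t,\zeta)=r-|\zeta|-\beta t.
$$
Consider the real forces $f$ on $(0,T)\times\Omega$ such that, for each $t\le T$, $f^\sharp$ extends holomorphically to $|\zeta|<r-\beta t$ with values in $L^6(0,t;L)$. For $T'\le T$, set
$$
N_{T'}(f)=\sup_{0<t\le T'}\ \sup_{|\zeta|<r-\beta t}\varrho(t,\zeta)^{1/2}\|f^\sharp(\zeta)\|_t.
$$
The forces with $N_T(f)<\infty$ form a Banach space.

Fix $T'\le T$, and write $N=N_{T'}$ and $W=(\mathcal Sf)^\sharp$. In what follows $t\le T'$, and the constants do not depend on $\beta$ or $T'$. By (6.6) and Cauchy's estimate,
$$
\|W\|_{\mathbb E_t}\le C\varrho^{-1/2}N(f),\qquad \|\nabla_\zeta W\|_{\mathbb E_t}\le C\varrho^{-3/2}N(f).
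$$
Insert these bounds in (6.2) and integrate in $t'$. Use also (6.3) and $t\le\beta^{-1}$. The result is
$$
\|W\|_t\le C\beta^{-1}N(f),\qquad \|\nabla_\zeta W\|_t+\delta\|\nabla W\|_t\le C\beta^{-1}\varrho^{-1/2}N(f).
$$
Moreover, $t^{5/6}\delta^{-3/2}=t^{1/12}\nu^{-3/4}$, so (6.4) gives
$$
\sup_{(0,t)\times\Omega}|\nabla W|\le C\nu^{-3/4}\varrho^{-1/2}N(f).
$$
Together with (6.7), these estimates imply
$$
N(\mathcal G\mathcal Sf)\le C\beta^{-1}N(f),\qquad
N(\mathcal Sf\cdot\nabla\mathcal Sg)\le C\beta^{-1}\nu^{-3/4}N(f)N(g). \tag{6.10}
$$
The pullbacks of both expressions are holomorphic in $\zeta$. This is clear on time intervals bounded away from $0$, and extends to $(0,t)$ by the locally uniform bounds just proved.

By (5.1) and $K\ge1$, we have $N_T(R)\le M\nu$. On the ball $N_T(f)\le2M\nu$, the map
$$
f\longmapsto-R-\mathcal G\mathcal Sf-\mathcal Sf\cdot\nabla\mathcal Sf
$$
has Lipschitz constant at most $C\beta^{-1}(1+4M\nu^{1/4})$. Choose $\beta$, independently of $\nu\le1$, so that this is at most $1/2$. The map then preserves the ball and has a fixed point $f$. The field $w=\mathcal Sf$ solves (6.1).

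*Step 5: dependence on time.* Applying (6.10) to the fixed point with $T'=t$ gives
$$
N_t(f)\le2N_t(R)\le Ct^{1/6}\nu\delta^{K-1}=Ct^{-5/6}\delta^{K+1}.
$$
At $\zeta=0$ we have $\varrho\ge r/2$. Hence, by (6.6),
$$
\|w\circ X\|_{\mathbb E_t}\le Ct^{-5/6}\delta^{K+1}.
$$
Hölder's inequality in time gives the bound in $L$, and (6.4) gives the uniform bounds. They pass from $w\circ X$ to $w$ because $X$ is volume preserving and uniformly bi-Lipschitz. ∎

## 7. Proof of the theorem

Set $u^\nu=u^a+w$. Expand the geometric coefficients of (5.2) in $y=\delta\eta$. This gives
$$
b_*=\sum_{k=0}^K\delta^k[b_k]+b',\qquad b_k\in\mathcal P,\qquad b_0=U_0,
$$
where $b'$ is a finite sum of terms $\delta^ic[U]$ with $i\ge K+1$, $c\in W^{1,\infty}$ and $U\in\mathcal P$. Therefore
$$
r^\nu=w+\delta^{K+1}u_{K+1}+\theta(y/h)b'+\big(b-\theta(y/h)b_*\big).
$$
For small $T$, the last term vanishes for $y\le h/4$, so it is exponentially small in $1/\delta$ in $L^2\cap W^{1,\infty}$. The two middle terms are $O(\delta^{K+1})$ in each norm of (1.1). Proposition 6 now proves assertion 3.

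By (5.7), the equation $P\mathcal I_0=0$ says exactly that $u^P(t,\sigma,\xi)=e+U_0(t,\sigma,\xi/\sqrt t)$ solves
$$
\partial_tu^P+P(u^P\cdot\nabla_\Gamma)u^P-\Big(\int_0^\xi\operatorname{div}_\Gamma u^P\,d\xi'\Big)\partial_\xi u^P-\partial_\xi^2u^P=\partial_te+P(e\cdot\nabla_\Gamma)e.
$$
Also $u^P|_{\xi=0}=0$ and $u^P\to e$ as $\xi\to\infty$. This is Prandtl's system. At $t=0$ the profile equation reduces to
$$
\partial_\eta^2U_0+\tfrac12\eta\,\partial_\eta U_0=0,\qquad U_0|_{\eta=0}=-u^{\rm in}|_\Gamma.
$$
Its decaying solution is $-u^{\rm in}\operatorname{erfc}(\eta/2)$. This proves assertion 1.

Finally, the expansion shows that $u^\nu$ is bounded, that $u^\nu-u_\infty\in C([0,T];L^2)$, and that
$$
\|\nabla u^\nu(t)\|_{L^\infty}+\|\nabla u^\nu(t)\|_{L^2}^2\le C(\nu t)^{-1/2}.
$$
The right side is integrable in time. The energy estimate for the difference of two solutions and Gronwall's lemma give uniqueness in the stated class. If $u_\infty=0$, then $u^\nu$ is a bounded finite-energy solution, so the Prodi–Serrin weak–strong uniqueness theorem identifies it with every Leray–Hopf solution. This proves assertion 2. ∎
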